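\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\numberwithin{defn}{section}

\begin{document}
\title[Median networks of prescribed depth]{On the size of median networks of prescribed depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the trade-off between size and depth for comparator networks that separate the $n/2$ smallest of $n$ values from the others. For every fixed $\beta>0$, the least size of such a network of depth at most $n^{\beta}$ is $(\max\{1-\beta,1/2\}+o(1))\,n\log_2 n$.
\end{abstract}

\maketitle

\section{Introduction}
A classical question in the theory of sorting asks how many comparisons a task requires when all of them must be chosen before the data are seen. We answer it asymptotically for the task of splitting the data at the median, and we show how the answer depends on the parallel time allowed. Logarithms are in base $2$ and $n$ is even.

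\begin{defn}
A \emph{comparator} acts on an ordered pair of wires, leaving the smaller of their two values on the first wire and the larger on the second. A \emph{network} is a sequence of layers, each made of comparators on disjoint pairs of wires. Its \emph{size} is the number of comparators and its \emph{depth} is the number of layers. A network on $n$ wires is a \emph{median network} if there are $n/2$ wires, the \emph{low} wires, that end with the $n/2$ smallest values for every input.
\end{defn}

\subsection{The size of selection networks}
We first recall what is known about networks that select the $t$ largest of $n$ values. A general reference is \cite[\S 5.3.4]{Kn}.

\begin{enumerate}
\item[i)] \emph{The lower bound.} Alekseev \cite{Al} proved in 1969 that $(n-t)\lceil\log(t+1)\rceil$ comparators are necessary. For the median this is $(\frac12+o(1))n\log n$.

\smallskip
\item[ii)] \emph{Fixed $t$.} Yao \cite{Ya} showed that Alekseev's bound is asymptotically sharp when $t$ is fixed.

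\smallskip
\item[iii)] \emph{The median.} The sorting networks of Ajtai, Koml\'os and Szemer\'edi \cite{AKS} give the order of magnitude $n\log n$. Pippenger \cite{Pi} constructed median networks of size $(2+o(1))n\log n$ and depth $O(\log^2n)$. Jimbo and Maruoka \cite{JM} replaced $2$ by any constant greater than $3/\log 3=1.89\ldots$, with depth $O(\log n)$.

\smallskip
\item[iv)] \emph{Few wires.} Exact sizes for some small $n$ have been obtained recently in \cite{Sm}.
\end{enumerate}

Thus the leading constant for the median was left between $1/2$ and $1.89\ldots$. It turns out that the constant depends on the depth.

\subsection{Size against depth}
\begin{defn}
We write $U(n,D)$ for the least size of a median network on $n$ wires of depth at most $D$, with $U(n,D)=\infty$ if there is none.
\end{defn}

Our main result is the following asymptotic formula.

\begin{thm}\label{main}
For every fixed $\beta>0$ we have
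$$U(n,n^{\beta})=\left(\max\left\{1-\beta,\tfrac12\right\}+o(1)\right)n\log n,\qquad (n\to\infty).$$
\end{thm}

It follows at once from Alekseev's bound and the next two theorems.

\begin{thm}\label{lower}
For $1\le D\le n/2$ we have $U(n,D)\ge n\log(n/D)-\frac32n$.
\end{thm}

\begin{thm}\label{upper}
For every fixed $0<\beta\le\frac12$ we have $U(n,n^\beta)\le(1-\beta+o(1))\,n\log n$.
\end{thm}

In particular the constant $1/2$ is attained in depth $\sqrt n$, and every family of networks that attains it has depth at least $n^{1/2-o(1)}$. So median networks of least size are very far from having least depth, which is $O(\log n)$.

Theorem \ref{lower} is a short variant of Alekseev's argument, and most of the work goes into Theorem \ref{upper}. On inputs of zeros and ones there are two jobs: to remove the ones from the low wires and to remove the zeros from the other wires. Each costs about $\frac12n\log n$ comparators. We use a device that can do either job, according to whether it has been filled with zeros or with ones, and we let the input decide where each job is done. A region with too many ones has to cause a device to be filled with zeros. This is a negation, whereas comparators are monotone. It is possible because the total number of ones is known, so that an excess in one region is a deficit in the rest. This principle is due to Berkowitz \cite{Be}, who used it for monotone circuits (see also \cite{Va}). Here it has to be carried out without copying any value, and with only approximate counts.

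\smallskip
Section \ref{sec:lem} collects the tools. Theorem \ref{lower} is proved in section \ref{sec:low}. Section \ref{sec:rounds} describes the parts from which our networks are built, and in section \ref{sec:up} we assemble them and prove Theorem \ref{upper}.

\section{Lemmata and quoted results}\label{sec:lem}
Comparators commute with nondecreasing maps. Hence a network is a median network as soon as it works on all inputs made of $n/2$ zeros and $n/2$ ones. Also $U(n,D)\le U(n+2,D)$: if two inputs are fixed to $-\infty$ and $+\infty$, they follow fixed paths, which can be deleted together with the comparators on them.

\begin{thm}[Ajtai, Koml\'os and Szemer\'edi \cite{AKS}]
Any $H$ wires can be sorted by a network of depth $O(\log H)$, and hence of size $O(H\log H)$.
\end{thm}

We always sort with these networks. To \emph{deal} a set of wires into $j$ parts is to sort it and then assign its wires cyclically to the parts. The number of wires in each part, and the number of ones, differ by less than $1$ from a $j$-th of the total.

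Given permutations $\pi_1,\dots,\pi_k$ of $[R]=\{1,\dots,R\}$, we put $(Pv)(\rho)=\frac1k\sum_jv(\pi_j\rho)$. We denote by $\lambda$ the $\ell^2$ norm of $P$ on the vectors of mean zero. The transpose $P^{T}$ has the same norm there.

\begin{lem}\label{exp}
There are absolute constants $C,c>0$ such that for all $R$ and $k$ one can choose $\pi_1,\dots,\pi_k$ with $\lambda\le Ck^{-c}$.
\end{lem}
\begin{proof}
Expanders of bounded degree exist in all sizes \cite{HLW}: there are $d$ and $\lambda_0<1$ such that for every $R$ some $d$ permutations have $\lambda\le\lambda_0$. Let $j$ be maximal with $d^j\le\sqrt k$. Take each of the $d^j$ products of $j$ of these permutations $\lfloor k/d^j\rfloor$ times, and complete the list with identities. Then $\lambda\le\lambda_0^j+k^{-1/2}$.
\end{proof}

The next lemma provides the device mentioned in the introduction, which we call a \emph{filter}. It is a randomly wired tournament in which winners meet winners and losers meet losers. Tournaments of this kind go back to Yao \cite{Ya} and to Leighton and Plaxton \cite{LP}.

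\begin{lem}\label{filter}
As $m\to\infty$ there are $m'=(1+o(1))m$, $\mu=m^{1-o(1)}$, and a network of depth $(2+o(1))\log m$ on $m'$ wires, $m$ of them marked, with the following property. For $b\in\{0,1\}$, if fewer than $\mu$ entries of a $0$--$1$ input differ from $b$, then all the marked wires end with $b$.
\end{lem}
Note that the filter has at most $(1+o(1))m\log m$ comparators.

\begin{proof}
Put $T=\lfloor\sqrt{\log m}\rfloor$, $\varepsilon=T^{-1/3}$ and $\mu=m2^{-5T/\varepsilon}$. Let $H\in[m,2m]$ be a multiple of $2^T$. We first build a tournament of depth $T$ on $H$ wires, indexed by a binary tree. The root holds all the wires. At each node of depth less than $T$ the wires are compared along a uniformly random perfect matching, chosen independently of the others. The minima go to one child and the maxima to the other. The \emph{level} of a node is the number of steps towards minima on the path to it.

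Place $s$ ones on given wires of a node, where $1\le s<\mu$, and zeros on its other wires. A \emph{collision} is a comparator in the subtree of this node that receives two ones. In each layer we reveal the partners of the ones, one at a time. There are at most $sT$ such steps, and each gives a collision with conditional probability at most $2^Ts/H$. Hence the probability that some node and some placement give more than $(1+\varepsilon)s$ collisions is at most
$$2^T\sum_{1\le s<\mu}\left(\frac{eH}s\,2^T\Big(\frac{2^Ts}H\Big)^{1+\varepsilon}\right)^s\le 2^T\sum_{s\ge1}2^{-2Ts}=o(1).$$
The same holds with zeros and ones exchanged. We fix matchings for which neither event occurs.

Now start with $s_0<\mu$ ones at the root, and let $s_i$ be the number of them that reach level $i$. A one rises in level only at a collision, and each collision raises exactly one. The nodes of level at least $i$ form disjoint subtrees, whose roots receive $s_i$ ones in total. Therefore
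$$\sum_{j>i}s_j\le(1+\varepsilon)s_i .$$
For $S_i=\sum_{j\ge i}s_j$ this gives $S_0\le3s_0$ and $S_{i+1}\le\frac{1+\varepsilon}{2+\varepsilon}S_i$. So $s_i\le3\left(\frac{1+\varepsilon}2\right)^is_0$.

We retain the wires of the leaves whose level is within $\varepsilon T$ of $T/2$. They hold at most $2^{-(1/2-o(1))T}s_0$ ones, and the symmetric statement holds for zeros. By Hoeffding's inequality the proportion of wires not retained is at most $2\exp(-2T^{1/3})$.

Finally we apply such tournaments in succession, each to the wires retained by the previous one, discarding fewer than $2^T$ wires each time to restore divisibility. After $(2+o(1))(\log m)/T=O(T)$ tournaments the minority value has disappeared from the retained wires. The total proportion of wires lost is $o(1)$, so we can start with $(1+o(1))m$ wires and end with at least $m$.
\end{proof}

\begin{lem}\label{part}
Let $M\ge10$ and $J\le M$, and let $G$ be a multiple of $J$. There are $M$ partitions of $[G]$ into classes of size $J$ with the following property. If $A\subset[G]$ and $|A|\le G/M^4$, then there are at most $6|A|$ pairs $(p,i)\in A\times[M]$ such that the class of $p$ in the $i$-th partition contains another element of $A$.
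\end{lem}
\begin{proof}
Choose the partitions uniformly and independently, and fix $A$ with $|A|=a\ge1$. In each partition, place the elements of $A$ one at a time. Each falls in a class that already meets $A$ with conditional probability at most $2aJ/G$. The number of pairs in the statement is at most twice the number of these events. The probability that some $A$ has at least $3a$ events is at most
$$\sum_{1\le a\le G/M^4}\binom Ga\binom{aM}{3a}\Big(\frac{2aJ}G\Big)^{3a}\le\sum_{1\le a\le G/M^4}\Big(8e(MJ)^3\frac{a^2}{G^2}\Big)^a\le\sum_{a\ge1}\Big(\frac{22}{M^2}\Big)^a<1.\qedhere$$
\end{proof}

The last lemma will settle the conflicts between regions that want the same filter. It is a continuous form of the usual peeling of a small set in an expander. For $0<\eta<1/6$ we put
$$\varphi(v)=\min\{1,\max\{0,v/\eta-1\}\},$$
so that $\varphi(v)=0$ for $v\le\eta$ and $\varphi(v)=1$ for $v\ge2\eta$.

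\begin{lem}\label{peel}
Let $\pi_1,\dots,\pi_k$ be permutations of $[R]$ with $\gamma:=4\lambda^2/\eta^2<1$, and let $\ell\ge1$ satisfy $\gamma^{2\ell}R<1$. Let $x^0\in[0,1]^R$ have mean at most $\eta/2$. Define, coordinate by coordinate,
\begin{equation}\label{rec}
y^i=\varphi(P^Tx^i),\qquad x^{i+1}=\min\{x^i,\varphi(Py^i)\},
\end{equation}
and put
\begin{equation}\label{u}
u(\rho,j)=\min_{0\le i\le\ell}\ \max\{1-x^i(\rho),\ y^i(\pi_j\rho)\}.
\end{equation}
\begin{enumerate}
\item[i)] If $x^0(\rho)=1$, then $u(\rho,j)\le1/3$ for at least $(1-6\eta)k$ values of $j$.
\item[ii)] For every $\sigma$ we have $u(\pi_j^{-1}\sigma,j)\ge2/3$ for at least $(1-6\eta)k$ values of $j$.
\end{enumerate}
\end{lem}
\begin{proof}
If $v\in[0,1]^R$ has mean at most $\eta/2$, then by Chebyshev's inequality each of $Pv$ and $P^Tv$ exceeds $\eta$ in at most $\gamma\|v\|_2^2\le\gamma\|v\|_1$ coordinates. By induction $x^i$ has at most $\gamma^{2i}R$ nonzero coordinates. Thus $x^\ell=y^\ell=0$.

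For i), let $i<\ell$ be the last index with $x^i(\rho)\ge2/3$. Then $\varphi((Py^i)(\rho))<1$, so $(Py^i)(\rho)<2\eta$. By Markov's inequality $y^i(\pi_j\rho)\le1/3$ for at least $(1-6\eta)k$ values of $j$. For these, the $i$-th term in \eqref{u} is at most $1/3$.

For ii), let $i$ be the first index with $y^i(\sigma)<2/3$. In the same way $x^i(\pi_j^{-1}\sigma)\le1/3$ for at least $(1-6\eta)k$ values of $j$. For these, the terms of index less than $i$ are at least $2/3$ by the choice of $i$. So are the remaining terms, because $x^0\ge x^1\ge\cdots$.
\end{proof}

\section{Shallow networks}\label{sec:low}
\subsection{Proof of Theorem \ref{lower}}
We use Alekseev's weights \cite{Al}, measured from a given input.

\begin{lem}\label{weights}
On a $0$--$1$ input $x$ with $n/2-s$ ones, where $0\le s\le n/2$, at least $\frac n2\log(s+1)$ comparators of a median network receive two zeros.
\end{lem}
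\begin{proof}
Give weight $0$ to the input wires that carry a one in $x$, and weight $1$ to the others. If a comparator receives weights $a$ and $b$, give weight $a+b$ to its minimum and $\min\{a,b\}$ to its maximum. By induction, a wire has weight $0$ exactly when it carries a one on input $x$, and a wire of weight $a$ can be made to carry a one by changing at most $a$ zeros of $x$ into ones. Hence every low wire ends with weight at least $s+1$.

The product of the positive weights starts at $1$. It is at most doubled by a comparator that receives two positive weights, and it is unchanged by any other comparator.
\end{proof}

Let $s=\lfloor n/(2D)\rfloor$, and take $0$--$1$ inputs $x\le y$ with $n/2-s$ and $n/2+s$ ones respectively. By Lemma \ref{weights} and its mirror image, at least $\frac n2\log(s+1)$ comparators receive two zeros on $x$, and at least $\frac n2\log(s+1)$ receive two ones on $y$. By monotonicity the two computations differ on exactly $2s$ wires at every moment. So each layer has at most $s$ comparators that are counted twice, and the size is at least
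$$n\log(s+1)-Ds\ge n\log(n/D)-\tfrac32n,$$
as claimed.

\section{Cleaning by rounds}\label{sec:rounds}
\subsection{Cells, blocks and workspace}
Fix a large integer $Q$ and a small $\eta>0$ with $1/\eta$ an integer. From now on $n\to\infty$, and implied constants may depend on $Q$ and $\eta$ unless we say otherwise. Put
$$\Lambda=\lceil\log n\rceil,\qquad J=\Lambda^2,\qquad m=2^{\lfloor\sqrt{\log n}\rfloor},\qquad M=mJ .$$
Let $K$ be the least multiple of $J$ with $2MK^Q\ge n$, and put $N=MK^Q$ and $W=2N/\Lambda$. Then
$$M=n^{o(1)},\qquad K=n^{1/Q-o(1)},\qquad N=(\tfrac12+o(1))n.$$
We will build a median network on $2N+W\ge n$ wires. We only need to consider inputs with equally many zeros and ones.

The wires are divided into two \emph{sides} $X$ and $Y$, of $N$ wires each, and a \emph{workspace} of $W$ wires. A \emph{stray} is a one in $X$ or a zero in $Y$. The network opens with an approximate halving, in the spirit of \cite{AKS}.

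\begin{lem}\label{start}
There are a network of depth $O(\log K)$, with an absolute implied constant, and a choice of $X$ and $Y$, such that this network always leaves at most $K^{Q-5}$ strays on each side.
\end{lem}
\begin{proof}
Let $a$ be an absolute integer constant such that, for large $K$, Lemma \ref{exp} with $K^a$ permutations gives $\lambda\le K^{-6}$. We may assume $Q\ge a+6$. Split the wires into groups of size $2K^{a+6}$. Deal each group into $K^a$ parts, and form new groups by sending the $j$-th part of group $\rho$ to group $\pi_j\rho$.

If $v$ lists the proportions of ones in the old groups, then $v$ has mean $1/2$, and the new proportions are within $K^{-6}$ of $P^Tv$. Their mean distance from $1/2$ is therefore at most $2K^{-6}$. Sort the new groups. Their lower halves hold at most $2(2N+W)K^{-6}\le K^{Q-5}$ ones in total, and their upper halves hold equally many zeros. Choose $X$ among the lower halves and $Y$ among the upper halves.
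\end{proof}

After this opening, every comparator that touches $X$ leaves its minimum in $X$ and its maximum in the workspace. Every comparator that touches $Y$ leaves its maximum in $Y$ and its minimum in the workspace. So \emph{strays can disappear, but they are never created or moved}. If each side has at most $S$ strays, then
\begin{equation}\label{balance}
\big|\#\{\text{ones in the workspace}\}-W/2\big|\le S.
\end{equation}

The wires of the workspace that are not currently in use form the \emph{reserve}. Whenever we draw on it, only $o(W)$ wires will be in use. Since $K^{Q-5}=o(W)$, sorting the reserve then produces $\lfloor W/3\rfloor$ wires known to carry zeros and as many known to carry ones. We call these \emph{fresh} zeros and ones. This costs $O(W\log n)=O(n)$ comparators.

Each side is divided into $K^Q$ \emph{cells} of $M$ wires, indexed by $[K]^Q$. For $1\le\tau\le Q$, a \emph{$\tau$-block} is a set of $K^\tau$ cells of one side obtained by fixing the last $Q-\tau$ coordinates. A cell is \emph{occupied} if it contains a stray. The \emph{load} of a block is its number of occupied cells, and a $\tau$-block is \emph{light} if its load is at most $K^{\tau-1}$. A light block stays light.

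\subsection{Stages and rounds}
A \emph{stage} consists of the following two operations.

\smallskip
\emph{Thinning.} For each $\tau=1,\dots,Q$ and each $\tau$-block of $X$, take the $M$ partitions of its cells given by Lemma \ref{part}. For each class of the $i$-th partition take a fresh zero, and compare it in turn with the $i$-th wire of every cell in the class. Do the same in $Y$ with fresh ones. This uses $O(N/J)=o(W)$ fresh wires, which afterwards return to the reserve, and $O(n)$ comparators.

A stray on the $i$-th wire of a cell can survive only if its class in the $i$-th partition contains another occupied cell. Since $K\ge M^4$, a light block of load $a$ is left with at most $6a$ strays.

\smallskip
\emph{Sweeping.} Every cell of $X$ is paired with a cell of $Y$, and each pair is given $m'$ wires of the workspace on which to run the filter of Lemma \ref{filter}. We repeat the following $J$ times: run the filter, compare its marked wires with the next $m$ wires of the cell of $X$, and then compare them with the next $m$ wires of the cell of $Y$. The pairing and the choice of the $m'$ wires will be specified below.

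We say that the cell of $X$ is \emph{served} if these $m'$ wires all carry zeros at the start, and that the cell of $Y$ is served if they all carry ones. A served cell with fewer than $\mu$ strays loses all of them. Indeed, if the filter starts with zeros, it can acquire ones only from the cell of $X$. It therefore always holds fewer than $\mu$ ones, and its marked wires carry zeros after every run. If it starts with ones the argument is the same, since comparisons with $X$ do not change a one in the filter.

\smallskip
A block is served if all its cells are. We have shown that a stage divides the load of a served light block by at least $\mu/6$. A \emph{round} is a sequence of
$$k=\left\lceil\frac{\log K}{(1-6\eta)\log(\mu/6)}\right\rceil\asymp\sqrt{\log n}$$
stages. We obtain the following.

\begin{lem}\label{round}
If a light block is served in at least $(1-6\eta)k$ stages of a round, then the round divides its load by at least $K$.
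\end{lem}

The filters of one stage have at most $K^QJ(1+o(1))m\log m=(1+o(1))N\log m$ comparators. All other work, including the preparation of the filter wires, will cost $O(n)$ per stage. Hence a round has size at most
\begin{equation}\label{cost}
(1+o(1))\,kN\log m=\frac{1+o(1)}{2Q(1-6\eta)}\,n\log n .
\end{equation}

In a \emph{plain round for $X$} the cells are paired arbitrarily, and in each stage every pair gets its own $m'$ fresh zeros. This is possible because $m'K^Q=o(W)$. All of $X$ is then served in every stage, and the round has depth $n^{o(1)}$. A plain round for $Y$ uses fresh ones.

\section{Networks of optimal size}\label{sec:up}
\subsection{Proof of Theorem \ref{upper}}
Take $Q$ so large that $r=\lfloor\beta Q\rfloor-4$ is positive. Note that $2r\le Q-8$. We begin with the network of Lemma \ref{start}.

Next we record where the strays are. For each $\tau=Q-r,\dots,Q-1$ and each cell of $X$, compare a fresh zero in turn with all the wires of the cell. It becomes a one exactly when the cell was occupied. For a $\tau$-block $\rho$, the $K^\tau$ wires obtained from its cells for this value of $\tau$ form the \emph{list} of $\rho$, which we keep out of the reserve. Let $c(\rho)$ be the number of ones put in the list at this moment. We do the same in $Y$, with zeros and ones exchanged. This takes $O(n)$ comparators, depth $n^{o(1)}$, and $O(K^Q)=o(W)$ wires.

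From now on the load of $\rho$ is at most $c(\rho)$. On each side and for each $\tau$ we have
\begin{equation}\label{sumc}
\sum_{\rho\ \text{a $\tau$-block}}c(\rho)\le K^{Q-5}.
\end{equation}
We say that a $\tau$-block $\rho$ is \emph{flagged} if $c(\rho)\ge K^{\tau-1}$. Unflagged blocks are light.

For $t=0,1,\dots,r$ we will arrange that the following hold on both sides.
\begin{enumerate}
\item[$(a_t)$] At most $K^{Q-5-t}$ cells are occupied.
\item[$(b_t)$] Every $(Q-t)$-block has load at most $K^{Q-5-2t}$.
\item[$(c_t)$] For $Q-r\le\tau<Q-t$, every unflagged $\tau$-block has load at most $K^{\tau-5-t}$.
\end{enumerate}
Four plain rounds for each side achieve this for $t=0$. To go from $t$ to $t+1$ we need the next lemma, whose proof we defer to \S\ref{sec:shared}.

\begin{lem}\label{shared}
Let $0\le t<r$, and suppose that $(a_t)$ and $(b_t)$ hold. There is a round, of size at most \eqref{cost} and depth at most $K^{t+3}n^{o(1)}$, in which each of the following blocks is served in at least $(1-6\eta)k$ stages:
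\begin{enumerate}
\item[i)] every flagged $(Q-t-1)$-block of $X$;
\item[ii)] every $(Q-t-1)$-block of $Y$.
\end{enumerate}
The same holds with $X$ and $Y$ exchanged. Each such round deals every list into two parts and keeps one of them as the list, and up to $2r$ such rounds may be performed.
\end{lem}

We perform both rounds of the lemma. Since loads never increase, the hypotheses still hold for the second one. By $(b_t)$ every $(Q-t-1)$-block is light. By ii) and Lemma \ref{round}, the load of every such block is divided by at least $K$, and so is the load of every light block inside it. This gives $(a_{t+1})$ and $(c_{t+1})$.

It remains to check $(b_{t+1})$. An unflagged $(Q-t-1)$-block had load at most $K^{Q-6-2t}$ by $(c_t)$, and it gains a factor $K$. A flagged one had load at most $K^{Q-5-2t}$ by $(b_t)$, and it gains a factor $K$ in each of the two rounds. In both cases the new load is at most $K^{Q-5-2(t+1)}$.

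When $t=r$ the $(Q-r)$-blocks are light, with load at most $K^{Q-5-2r}$. After $Q-2r$ further plain rounds for each side no stray is left. By \eqref{balance} the workspace then holds exactly $W/2$ ones. We sort it, and take as low wires its lower half together with $X$. This is a median network.

Its depth is at most $K^{r+2}n^{o(1)}\le n^{\beta-2/Q+o(1)}$, which is less than $n^\beta$ for large $n$. The number of rounds is
$$2\big(4+r+(Q-2r)\big)\le2\big((1-\beta)Q+9\big).$$
By \eqref{cost} and Lemma \ref{start} there is an absolute constant $C_0$ such that
$$\limsup_{n\to\infty}\frac{U(n,n^\beta)}{n\log n}\le\frac{1-\beta+9/Q}{1-6\eta}+\frac{C_0}Q .$$
Letting $Q\to\infty$ and $\eta\to0$ gives Theorem \ref{upper}.

\subsection{Proof of Lemma \ref{shared}}\label{sec:shared}
The two statements are symmetric under the exchange of zeros with ones, so we prove the first. Put
$$\tau=Q-t-1,\qquad R=K^{t+1},\qquad w=K^{Q-5-2t},$$
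and note that $w\ge1$ and $K^{\tau-1}/R=K^2w$. Each side has $R$ blocks of $K^\tau$ cells, which we call \emph{regions}. For the regions $\rho$ of $X$ let
$$x^0(\rho)=\min\{1,c(\rho)/K^{\tau-1}\}.$$
Then $x^0(\rho)=1$ if $\rho$ is flagged, and by \eqref{sumc} the mean of $x^0$ is at most $K^{-4}$. Take $k$ permutations of $[R]$ from Lemma \ref{exp}. Since $k\to\infty$, Lemma \ref{peel} applies with some $\ell=o(\log n)$.

A \emph{register} is a set of wires of the workspace, and its \emph{value} is the proportion of ones in it. We will first obtain registers whose values are close to $x^0(\rho)$ and $1-x^0(\rho)$. From them we compute the numbers $u(\rho,j)$ of \eqref{u}, and the resulting registers supply the wires of the filters.

\subsubsection{The registers for $x^0$ and $1-x^0$}
Deal the reserve and every list, of both sides and all block sizes, into two parts. One part of each is kept and the other is \emph{spent}. Let $\alpha=2^{-h}$ if this is the $h$-th time that the lists are halved. Thus $\alpha\ge2^{-Q}$.

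For a region $\rho$ of $X$, let $A_\rho$ be the spent part of its list. It has $\alpha K^\tau+O(1)$ wires and $\alpha c(\rho)+O(1)$ ones. Distribute all the other spent wires, in any fixed way, among sets $B_\rho$ with the same indices.

By $(a_t)$ each side has at most $E=MK^{Q-5-t}$ strays, and the number of lists is $O(K^r)=O(E)$. So by \eqref{balance} there are $W/2+O(E)$ spent wires, and they hold $W/4+O(E)$ ones.

The indices $\rho$ form the grid $[K]^{t+1}$. For each of its coordinates in turn we do the following. Deal every $A_\rho$ and every $B_\rho$ into $K$ parts, and send one part of each to each of the $K$ indices that agree with $\rho$ outside this coordinate. The part of $A_\rho$ sent to $\rho$ itself is the new $A_\rho$. All other parts received by $\rho$ form the new $B_\rho$.

Each such step divides the number of ones in $A_\rho$ by $K$, with error less than $1$. It replaces the number of ones in $A_\rho\cup B_\rho$ by the average of these numbers along a line of the grid, with error at most $2K$. Since $E/R+K=O(Kw)$, at the end we have
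\begin{align}
\#\{\text{ones in }A_\rho\}&=\frac{\alpha c(\rho)}R+O(1),\label{A}\\
\#\{\text{ones in }B_\rho\}&=\frac W{4R}-\frac{\alpha c(\rho)}R+O(Kw).\label{B}
\end{align}
Counting wires in the same way gives $|A_\rho|=\alpha K^3w+O(1)$ and $|B_\rho|=(\frac12+o(1))W/R$.

Let $q=k(6/\eta^2)^{\ell+1}=n^{o(1)}$, and let $Z_0$ be the largest multiple of $q$ not exceeding $\alpha K^2w$. Note that $Z_0=o(W/R)$. Sort each $A_\rho$ and each $B_\rho$, and number their wires starting from the largest value. From $A_\rho$ take the first $Z_0$ wires. From $B_\rho$ take the $Z_0$ consecutive wires that end at position $\lfloor W/(4R)\rfloor$. By \eqref{A} and \eqref{B} these two registers have values
$$x^0(\rho)+O(1/K)\qquad\text{and}\qquad1-x^0(\rho)+O(1/K).$$
So far we have used $O(W\log n)=O(n)$ comparators and depth $O(\log n)$.

\subsubsection{Computing with registers}
The following operations are available.
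\begin{enumerate}
\item[i)] \emph{Splitting.} Dealing a register of size $jz$ into $j$ parts gives $j$ registers of size $z$, with values within $1/z$ of the original one. Keeping only one part shrinks the register.
\item[ii)] \emph{Averaging.} The value of a union of disjoint registers of equal size is the mean of their values.
\item[iii)] \emph{Minimum and maximum.} Sort two registers of equal size and compare their wires in order. The minima form a register with the smaller value and the maxima one with the larger value.
\item[iv)] \emph{Ramps.} Sort a register of size $z$ and value $v$. The wires in positions $\eta z+1,\dots,2\eta z$ from the top have value $\varphi(v)$. Those in the same positions from the bottom have value $1-\varphi(1-v)$.
\end{enumerate}

Suppose that we have registers of size $z$ for the coordinates of $x^i$. Split each into three, and set one copy aside. Split the second copy into $k$ parts, regroup the parts according to the permutations, and apply a ramp. This gives registers of size $\eta z/3$ for $y^i$. Split each of them into two, and set one copy aside. From the other copy we obtain, in the same way, registers of size $\eta^2z/6$ for $\varphi(Py^i)$. Shrink the third copy of $x^i$ to this size and take minima. By \eqref{rec} we now have registers of size $\eta^2z/6$ for $x^{i+1}$.

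Starting from the registers for $1-x^0$, the same procedure with the second ramp and with maxima computes $1-y^i$ and $1-x^{i+1}$. We run both procedures for $i=0,\dots,\ell$.

Now split each of the copies of $1-x^i(\rho)$ and $y^i(\sigma)$ that were set aside into $k$ parts, and shrink all the parts to the size $Z=Z_0/q$. By the choice of $q$ all the divisions above are exact. Evaluating \eqref{u} with operation iii), we obtain disjoint registers $V(\rho,j)$ of size $Z$, where
\begin{equation}\label{Z}
Kw\le Z\le K^2w.
\end{equation}

Each iteration multiplies the largest error in the values by at most $\eta^{-2}$ and adds $O(1/Z)$. Minima and maxima do not increase it. Hence $V(\rho,j)$ has value
$$u(\rho,j)+O(\eta^{-2\ell}/K)=u(\rho,j)+o(1).$$
These computations involve at most $2RZ_0\le2K^{\tau-1}$ wires and have depth $O(\ell\log n)$, so they use $o(n)$ comparators. All spent wires outside the $V(\rho,j)$ return to the reserve, and again only $o(W)$ wires are in use.

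\subsubsection{The stages of the round}
In the $j$-th stage we pair the cells of the region $\rho$ of $X$ with those of the region $\pi_j\rho$ of $Y$. The $R$ pairs of regions are swept in parallel. For each of them we repeat the following until all its cells have been swept: sort $V(\rho,j)$, form $\lfloor Z/(20m')\rfloor$ disjoint sets of $m'$ wires from its middle tenth, and use these sets to sweep that many pairs of cells at once.

By \eqref{Z} we have $Z\le K^\tau$, so there are $O(mK^\tau/Z)=O(mK^{t+3})$ repetitions. Each has depth $n^{o(1)}$, which gives the stated depth of the round. The sorting in one stage costs
$$R\cdot O(mK^\tau/Z)\cdot O(Z\log n)=O(mK^Q\log n)=O(n)$$
comparators, so \eqref{cost} applies.

By $(b_t)$ the two regions contain at most $2Mw=o(Z)$ strays. The value of $V(\rho,j)$ therefore stays within $o(1)$ of $u(\rho,j)$ throughout the stage. If $u(\rho,j)\le1/3$, its middle tenth consists of zeros after every sorting, and the region $\rho$ of $X$ is served. If $u(\rho,j)\ge2/3$, its middle tenth consists of ones, and the region $\pi_j\rho$ of $Y$ is served. Parts i) and ii) of Lemma \ref{peel} now give parts i) and ii) of Lemma \ref{shared}. \qed

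\end{document}
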